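\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\cV}{\mathcal V}\newcommand{\cW}{\mathcal W}\newcommand{\cF}{\mathcal F}
\newcommand{\lan}{\langle}\newcommand{\ran}{\rangle}
\newcommand{\eps}{\varepsilon}\newcommand{\pq}{\preccurlyeq}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\ash}{arcsinh}
\newtheorem{thm}{Theorem}\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}\newtheorem{cor}{Corollary}
\theoremstyle{remark}\newtheorem{rema}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Ballistic pairs in the Aubry--Andr\'e--Hubbard model]{Ballistic Pairs and Absolute Continuity in the Insulating Phase of the Aubry--Andr\'e--Hubbard Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
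For two identical particles with on-site interaction in the almost Mathieu potential,
$$H_{\theta,U}=h_\theta\otimes1+1\otimes h_\theta+U\delta_{n_1n_2},$$
$$(h_\theta u)_n=-(u_{n+1}+u_{n-1})-2\lambda\cos2\pi(\theta+n\alpha)\,u_n,$$
we ask whether the interaction can destroy the localization which holds for $U=0$ and $\lambda>1$. We prove that it can. If $1\le\lambda\le\frac65$ and $\alpha$ is any sufficiently small irrational number, there is an interval of values $U>0$, exponentially small in $1/\alpha$, for which $H_{\theta,U}$ has absolutely continuous spectrum at every phase. Two particles placed at the bottom of a potential well then escape ballistically with positive probability, and no time average is needed.
\end{abstract}

\section{Introduction and main result}

For the almost Mathieu (or Aubry--Andr\'e, or Harper) operator
$$(h_\theta u)_n=-(u_{n+1}+u_{n-1})-2\lambda\cos2\pi(\theta+n\alpha)\,u_n,\quad n\in\Z,$$
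with $\lambda>0$ and $\alpha\in\R\setminus\mathbb Q$, we study the two-particle equation on $\ell^2(\Z^2)$
\begin{equation}\label{eq}
{\rm i}\frac{d}{dt}u(t)=H_{\theta,U}\,u(t),\qquad H_{\theta,U}=h_\theta\otimes1+1\otimes h_\theta+U\delta_{n_1n_2}.
\end{equation}
The last term is the Hubbard interaction. Symmetric solutions describe two bosons, or two electrons in a singlet state. Their spreading is measured by
$$\lan u(t)\ran_p^2:=\sum_{n\in\Z^2}(1+|n|^p)|u_n(t)|^2 .$$

If $U=0$ and $\lambda>1$, the system is an insulator. By Jitomirskaya \cite{J}, for Diophantine $\alpha$ and a.e.\ $\theta$, the operator $h_\theta$ has a basis of exponentially decaying eigenfunctions, and hence so does $H_{\theta,0}$. By Simon \cite{Si}, this forces $\lan u(t)\ran_2=o(t)$ for finitely supported $u(0)$.

The first studies of the case $U\ne0$ found that the interaction strengthens localization \cite{Sh,BBJS1}; see also \cite{DO}. Flach--Ivanchenko--Khomeriki \cite{FIK} then observed numerically that, for certain $U$ and $\lambda>1$, bound pairs cross the whole sample ballistically. Frahm--Shepelyansky \cite{FS} confirmed this on much larger samples, named these pairs ``freed by interaction kinetic states'', and raised their spectral nature as a mathematical problem. The later computations in \cite{TFA} indicate that the observed states are multifractal.

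On the rigorous side, Bourgain--Kachkovskiy \cite{BK} proved localization for two interacting quasi-periodic particles at large coupling, outside neighbourhoods of finitely many energies in the case of the cosine. They record the prediction of \cite{FS} as a conjecture. They also announce joint work with Jitomirskaya on absolutely continuous (a.c.\ for short) spectrum for $U\gg\lambda$, when the two particles have phases which differ by about half a period. In that regime the particles feel almost opposite potentials, which cancel on the diagonal. In \eqref{eq} the potentials are equal and add up, and to our knowledge no delocalization has been proved for \eqref{eq} with $\lambda>1$.

In this paper we show that the Hubbard interaction does free pairs in the insulating phase of \eqref{eq}. Let
\begin{equation}\label{Gamma}
\Gamma:=8\int_0^{\pi/4}\Big(\ash\frac{\cos y}{\sqrt\lambda}-\ash\frac{\sin y}{\sqrt\lambda}\Big)dy>0 .
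\end{equation}

\begin{thm}\label{main}
Given $1\le\lambda\le\frac65$, there is $\alpha_0=\alpha_0(\lambda)>0$ such that the following holds for every irrational $\alpha\in(0,\alpha_0)$. There is a non-empty open interval $I$, on which
$$U=\exp\Big(-\frac{\Gamma+o(1)}{2\pi\alpha}\Big)\quad\text{as }\alpha\to0,$$
such that for every $U\in I$, every $\theta$, and every $n_0\in\Z$ with $\dist(\theta+n_0\alpha,\Z)\le\alpha/2$:
\begin{itemize}
\item[1)] The spectral measure of $\delta_{(n_0,n_0)}$ for $H_{\theta,U}$ has a non-zero a.c.\ part.
\item[2)] There is $v>0$ such that the solution of \eqref{eq} with $u(0)=\delta_{(n_0,n_0)}$ satisfies
$$\liminf_{t\to\infty}\sum_{|n_1|,|n_2|\ge vt}|u_n(t)|^2>0.$$
\end{itemize}
In particular, $\liminf_{t\to\infty}t^{-p}\lan u(t)\ran_p^2>0$ for every $p>0$.
\end{thm}

Together with \cite{J}, this gives the following.

\begin{cor}
Let $1<\lambda\le\frac65$ and let $\alpha\in(0,\alpha_0)$ be Diophantine. For a.e.\ $\theta$, the operator $H_{\theta,0}$ has Anderson localization, while for $U\in I$ the operator $H_{\theta,U}$ has a.c.\ spectrum and ballistic transport in the bosonic subspace.
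\end{cor}

\begin{rema}
Multiplication by $(-1)^{n_1+n_2}$ conjugates $H_{\theta,U}$ to $-H_{\theta+1/2,-U}$. So there is a corresponding result for attractive interactions.
\end{rema}

\begin{rema}
The theorem establishes the phenomenon for all small frequencies. It does not cover the golden mean frequency and the coupling $\lambda=5/4$ at which most computations of \cite{FIK,FS} were made. Our a.c.\ spectrum lies in a gap of $\sigma(H_{\theta,0})$, and the interval $I$ is very short. The number $\frac65$ is used only to ensure that $4\pi\log\lambda<\Gamma$.
\end{rema}

A second motivation is the stability of localization. For random potentials, localization persists under sufficiently weak interactions (see \cite{AW}), and \cite{BK} points out that the quasi-periodic analogue is largely open. Since $\sup I\to0$ as $\alpha\to0$, there can be no such statement with a threshold for $U$ that depends on $\lambda$ alone, even for almost every frequency.

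\medskip
\noindent{\bf Idea of Proof.}
For small $\alpha$ the potential consists of wide wells at distance $L=1/\alpha$. As in Helffer--Sj\"ostrand \cite{HS}, the lowest states of the wells span a subspace on which $h_\theta$ is close to a new almost Mathieu operator. Its hopping $J$ is exponentially small, and its potential is $-2\tilde J\cos2\pi s$, where $s$ is the offset of the lattice from the centre of a well and $\tilde J\approx\lambda^LJ$. A weak repulsion splits off a band of doubly occupied wells, which was computed to first order in \cite{BBJS2}. A pair in this band is heavy, with hopping $T\approx J^2/U\ll\tilde J$, so one expects it to be localized.

Our main observation is that the interaction energy also depends on $s$. It is largest when a site lies at the centre of the well, which is where the one-particle energy is smallest. For a suitable $U$ the first harmonics of the two contributions cancel. A similar cancellation makes solitons mobile at the ``transparent points'' of some nonlinear lattices \cite{MCKC}. Two difficulties remain.
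\begin{itemize}
\item Every other harmonic must be smaller than $T$, including those of higher order in $U$. We obtain this from Agmon estimates with a weight depending only on the total momentum, which commutes with the interaction.
\item The pair operator has infinite range, and its frequency $1/\alpha$ may be Liouvillean. We make it tridiagonal by an energy-dependent congruence and apply a theorem of Avila--Fayad--Krikorian \cite{AFK}. The general bound for a.c.\ states \cite{La} is averaged in time. To remove the average we differentiate generalized eigenvectors in the energy, as Zhao \cite{Z} and Zhang--Zhao \cite{ZZ} do for Schr\"odinger operators.
\end{itemize}

\section{Preliminaries and notations}

\subsection{Wells and duality}\label{wells}
Put $L=1/\alpha$, $b=2\pi\alpha$, $\omega=\sqrt\lambda\,b$, $V(x)=2\lambda(1-\cos bx)$ and
$$(hf)(x)=(2+V(x))f(x)-f(x+1)-f(x-1).$$
This operator acts on $\ell^2(\Z+s)$ for each $s\in\R$, and for $s=\theta L$ it is $h_\theta+2+2\lambda$. It also acts on $L^2(\R)$, the direct integral of these spaces over $s\in[0,1)$. Let $D$ be the projection on the diagonal $x_1=x_2$, and
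$$H_0=h\otimes1+1\otimes h,\qquad H=H_0+UD .$$
These act on $\ell^2((\Z+s)^2)$ and on the direct integral $L^2(\Omega)$, where $\Omega=\{x\in\R^2:x_1-x_2\in\Z\}$.

A tilde denotes the same object with $\lambda$ replaced by $1/\lambda$. The unitary map $\cF f(u)=\alpha^{1/2}\int e^{-{\rm i}bxu}f(x)dx$ turns $h$ into $\lambda\tilde h$. Similarly,
$$\cF_2f(u)=\alpha\int_\R\sum_{x_2\in\Z+x_1}e^{-{\rm i}b(x_1u_1+x_2u_2)}f(x)\,dx_1$$
is unitary from $L^2(\Omega)$ to $L^2(\tilde\Omega)$, where $\tilde\Omega=\R^2/\Z(L,-L)$. It turns $H_0$ into $\lambda(\tilde h\otimes1+1\otimes\tilde h)$, and by Poisson's formula
\begin{equation}\label{poisson}
\cF_2(f_1\otimes f_2)(u)=\sum_{j\in\Z}\cF f_1(u_1+jL)\,\cF f_2(u_2-jL).
\end{equation}
Since $D$ commutes with translations along the diagonal, $\cF_2D\cF_2^{-1}$ commutes with multiplication by any bounded function of $u_1+u_2$.

\subsection{Tunneling rates}
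Let $\kappa(y)=2\ash(\sqrt\lambda\,|\sin(y/2)|)$, so that $2\cosh\kappa(bx)=2+V(x)$. Define
$$\Phi(x)=\int_0^{|x|}\kappa(by)\,dy,\qquad \Psi(u)=\int_0^{|u|}\tilde\kappa\big(\tfrac b2\dist(y,L\Z)\big)\,dy .$$
We have $c\min(x^2/L,|x|)\le\Phi(x)\le\omega x^2/2$. Since the integrands are even and $L$-periodic,
\begin{equation}\label{triangle}
\Phi(x)+\Phi(x-jL)\ge|j|\Phi(L),\qquad \Phi(x)\le\Phi(x-jL)+|j|\Phi(L),
\end{equation}
and the same holds for $\Psi$. The relevant scales are
$$a=e^{-\Phi(L)},\quad \tilde a=e^{-\tilde\Phi(L)},\quad \tau=e^{-4\tilde\Phi(L/4)}=e^{-\Psi(L)},\quad \sigma=\tilde a/\tau .$$
Each of them equals $e^{-cL}$ for some $c=c(\lambda)>0$.

\begin{lemma}\label{rates}
\begin{enumerate}
\item We have $\tilde a=\lambda^La$ and $\sigma=e^{-\Gamma/b}$. If $1\le\lambda\le\frac65$, then $\tilde a^2\le e^{-cL}a^2/\sigma$.
\item If $u_1+\dots+u_4=kL$ with $k\in\Z\setminus\{0\}$, then $e^{-\sum\tilde\Phi(u_i)}\le\tau\tilde a^{|k|-1}$. For $k=1$, equality holds only when every $u_i=L/4$.
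\item We have $\Psi(u_1+u_2)\le\tilde\Phi(u_1)+\tilde\Phi(u_2)$.
\end{enumerate}
\end{lemma}
The proof is given in the appendix.

\subsection{Weighted resolvent estimates}
Let $A$ be $h$ on $\Z+s$, or $H_0$ on $(\Z+s)^2$, or $\tilde h\otimes1+1\otimes\tilde h$ on $\tilde\Omega$. Let $\mathsf V$ be its potential. The zeros of $\mathsf V$, which are the points with all coordinates in $L\Z$, are called wells. A bounded real function $\varphi$ is \emph{$\delta$-admissible} if it is constant on the cube of radius $\delta L$ around each well, and
$$\sum_{i,\pm}\big(\cosh(\varphi(x\pm e_i)-\varphi(x))-1\big)\le(1-\delta)\mathsf V(x).$$
We write $\|B\|_\varphi=\|e^\varphi Be^{-\varphi}\|$.

\begin{lemma}\label{agmon}
If $\varphi$ is $\delta$-admissible, $|z|\le C_0/L$ and $\|(A-z)^{-1}\|\le C_0L$, then $\|(A-z)^{-1}\|_\varphi\le CL$ for large $L$, where $C=C(\lambda,\delta,C_0)$.
\end{lemma}
This is also proved in the appendix. Given a small $\eta>0$, define $\varphi$ and $\psi$ like $\Phi$ and $\Psi$, with the integrand multiplied by $1-\eta$ and set to zero where $\dist(y,L\Z)<\eta L$. Then
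$$(1-C\eta)\Phi-C\eta L\le\varphi\le(1-\eta)\Phi,$$
and likewise for $\psi$ and $\Psi$. In the three cases we use respectively
\begin{equation}\label{weights}
\varphi(x),\qquad \varphi_n(x):=\varphi(x_1-n_1L)+\varphi(x_2-n_2L),\qquad \psi(u_1+u_2).
\end{equation}
For large $L$, the minimum of any of these with a constant is $\eta/2$-admissible. For the first two, this follows from the convexity of $\cosh$. For the third we also use that, with $d=\dist(u_1+u_2,L\Z)$,
$$4\big(\cosh\tilde\kappa(bd/2)-1\big)=2\tilde V(d/2)\le\tilde V(u_1)+\tilde V(u_2).$$
All our bounds are independent of the truncation, so we will not mention it again.

\subsection{Reduction to a spectral subspace}
The following construction is standard (cf.\ \cite[I.4.6]{K}).

\begin{lemma}\label{nagy}
Let $K$ be bounded and self-adjoint, let $P'$ be a spectral projection of $K$, and let $P$ be an orthogonal projection with $\|P'-P\|<1$. Put $N=1-(P'-P)^2$. Then $\cV=P'PN^{-1/2}$ maps $\Ran P$ isometrically onto $\Ran P'$. If $\|\cdot\|'$ is a Banach algebra norm for which $\|P\|'$ is bounded and $\eta=\|P'-P\|'$ is small, then in this norm $\cV=P+O(\eta)$ and
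$$\cV^*K\cV=PKP+PK(1-P)(P'-P)P+O\big(\eta^2\|PKP\|'+\eta^3\|PK(1-P)\|'\big).$$
\end{lemma}
\begin{proof}
The operator $N$ commutes with $P$ and $P'$, and $PP'P=NP$. Hence $\cV^*\cV=P$, $\cV\cV^*=P'$, and
$$\cV^*K\cV=N^{-1/2}PKP\,N^{1/2}+N^{-1/2}PK(1-P)(P'-P)PN^{-1/2}.$$
Now use $N^{\pm1/2}=1+O(\eta^2)$.
\end{proof}

\subsection{Quasi-periodic matrices and cocycles}
A matrix $A(s)=(A_{mn}(s))_{m,n\in\Z^\nu}$, $\nu=1,2$, is \emph{quasi-periodic} if it is continuous and $1$-periodic in $s$ and $A_{m+\mathbf 1,n+\mathbf 1}(s)=A_{mn}(s-L)$, where $\mathbf 1=(1,\dots,1)$. Let $\|A\|_*$ be the supremum of the row sums and the column sums of
$$e^{2|m-n|}\sum_{k\in\Z}|\hat A_{mn}(k)|\,e^{2\pi|k|}.$$
This is a Banach algebra norm which dominates $\|A(s)\|$.

We will use the following case of \cite[Theorem 1.3]{AFK}. For an irrational $\alpha'$ with denominators $(q_i)$, let
$$\mathcal Q(\alpha',\gamma_0)=\{\rho\in\T:\dist(2q_i\rho,\Z)>\gamma_0\max(q_i^{-1},q_{i+1}^{-1/4})\ \text{for all }i\}.$$
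Its complement has measure at most $C\gamma_0$, uniformly in $\alpha'$.

\begin{thm}[Avila--Fayad--Krikorian]\label{afk}
For each $\gamma_0>0$ there is $\epsilon>0$ such that the following holds for every irrational $\alpha'$. Let $A:\T\to SL(2,\R)$ be analytic and $\epsilon$-close to a constant rotation on $|\Im s|<1$. Assume that the fibered rotation number of $(\alpha',A)$ lies in $\mathcal Q(\alpha',\gamma_0)$. Then there is an analytic $Z:\T\to SL(2,\R)$ with $\|Z-{\rm id}\|<\gamma_0$ and $Z(s+\alpha')A(s)Z(s)^{-1}\in SO(2,\R)$.
\end{thm}

\subsection{Notations}
1) The coupling $\lambda$ is fixed and $L$ is large. Positive constants $c,C$ do not depend on $L$, and $o(\cdot)$ refers to $L\to\infty$.

2) For $0<Y\le1$, we write $X\pq Y$ if for every $\eps>0$ we have $|X|\le e^{\eps L}Y^{1-\eps}$ once $L$ is large, uniformly in all other variables. Note that $\sum_{x\in\Z+s}e^{-\eps\Phi(x)}\le C_\eps L$, so summation or integration against a small power of $e^{-\Phi}$ does not affect such a bound.

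3) $|m|$ is the $\ell^1$-norm, $\hat f(k)$ is the $k$-th Fourier coefficient in $s$, and $(\Delta u)_n=u_{n+1}+u_{n-1}$.

\section{Wannier functions for the lowest level}

In this section $\lambda>0$ is arbitrary, so the results also apply to $1/\lambda$. Let $g(x)=(\omega/\pi)^{1/4}e^{-\omega x^2/2}$, and let $\Pi$ be the spectral projection of $h$ for $[0,2\omega]$. The construction below is a version of the one in \cite{HS}. We give the proof because we need $\lambda\neq1$ and a pointwise lower bound.

\begin{prop}\label{wannier}
For large $L$, we have $\sigma(h)\subset[\omega-CL^{-2},\omega+CL^{-2}]\cup[(3-o(1))\omega,\infty)$. There is a real, even, continuous function $w$ with $\cF w=\tilde w$, such that for every $s$ the functions $w_m=w(\cdot-mL)$, $m\in\Z$, form an orthonormal basis of $\Ran\Pi$ in $\ell^2(\Z+s)$. With $\beta_j(s):=\lan w_0,hw_j\ran_{\ell^2(\Z+s)}$, the following hold.
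\begin{enumerate}
\item $w=g+O(1/L)$ in $\ell^2(\Z+s)$, and $w\pq e^{-\Phi}$. Moreover $w(x)\ge e^{-\Phi(x)-o(L)}$ for $|x|\le0.6L$.
\item $\beta_j(s)\pq a^{|j|}$ and $\hat\beta_j(k)\pq\tilde a^{|k|}$.
\item The numbers $J:=-\hat\beta_1(0)$ and $\tilde J:=-\hat\beta_0(1)$ satisfy $J=ae^{o(L)}$ and $\tilde J=\tilde ae^{o(L)}$. In particular they are positive. Moreover
$$\sum_{k\ne0}|\hat\beta_1(k)|e^{2\pi|k|}\le ae^{-cL}.$$
\end{enumerate}
\end{prop}

\subsection{Construction and upper bounds}
If $f\in\ell^2(\Z+s)$ is supported in $|x|\le3L/4$, then
$$\lan f,hf\ran\ge(3-o(1))\omega\|f\|^2-2\omega|\lan g,f\ran|^2 .$$
Indeed, suppose a sequence of unit vectors violates this. Interpolate them linearly and rescale by $y=\sqrt\omega x$. The resulting functions are bounded in $H^1(\R)\cap L^2(y^2dy)$, so a subsequence converges in $L^2$. By lower semicontinuity, the limit violates the corresponding inequality for $-\partial_y^2+y^2$, whose lowest eigenvalues are $1$ and $3$.

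Let $G\xi=\sum_m\xi_mg(\cdot-mL)$. Take a partition $\sum_m\chi(x/L-m)^2=1$, where $\chi$ is smooth, equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac34,\frac34]$. The localization error is $O(L^{-2})$, so
$$h\ge(3-o(1))\omega-2\omega GG^*.$$
Also $G^*G=1+O(e^{-cL})$, and Taylor's formula gives $\|(h-\omega)G\|=O(L^{-2})$. Thus, up to $O(L^{-2})$, $h$ is the direct sum of $\omega$ on $\Ran G$ and an operator $\ge(3-o(1))\omega$ on its complement. This locates $\sigma(h)$, and shows that $\Pi$ differs by $O(1/L)$ from the projection on $\Ran G$. So $\mathcal G:=G^*\Pi G=1+O(L^{-2})$, and the vectors
$$w_m:=\Pi G\mathcal G^{-1/2}\delta_m$$
form an orthonormal basis of $\Ran\Pi$. Let $w$ be equal to $w_0$ on each $\Z+s$. It is real and continuous, and $w=g+O(1/L)$. Since translation by $L$ and reflection commute with $h$, we have $w_m=w(\cdot-mL)$, and $w$ is even.

Lemma \ref{agmon} on the circle $|z-\omega|=\omega$ gives $\|\Pi\|_\varphi\le C$. As $\|e^\varphi g\|\le C$ and $\eta$ is arbitrary, $\Pi g\pq e^{-\Phi}$. By \eqref{triangle}, $\mathcal G_{mn}\pq a^{|m-n|}$. Hence, for each $\eps$, $\mathcal G-1$ is $o(1)$ in the Schur norm with weight $a^{-(1-\eps)|m-n|}$. The binomial series gives $(\mathcal G^{-1/2})_{mn}\pq a^{|m-n|}$. Using \eqref{triangle} again, we get $w\pq e^{-\Phi}$ and $\beta_j\pq a^{|j|}$.

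In $L^2(\R)$ we can write $w=(\Pi GG^*\Pi)^{-1/2}\Pi g$, with the inverse taken on $\Ran\Pi$. By Parseval's identity in $s$,
$$GG^*=\sum_{m,k}|g_{mk}\ran\lan g_{mk}|,\qquad g_{mk}(x)=e^{2\pi{\rm i}kx}g(x-mL).$$
The map $\cF$ sends $\Pi$ to $\tilde\Pi$ and $g$ to $\tilde g$, and it sends $g_{mk}$ to $\tilde g_{k,-m}$ up to a phase. Therefore $\cF w=\tilde w$, and
\begin{align*}
\hat\beta_j(k)&=\int e^{-2\pi{\rm i}kx}w(x)(hw)(x-jL)\,dx\\
&=\lambda\int e^{-2\pi{\rm i}ju}\,\tilde w(u-kL)(\tilde h\tilde w)(u)\,du .
\end{align*}
This proves (2). It also shows that $\hat\beta_0(1)$ is $\lambda$ times the mean of $\tilde\beta_1$. So the assertion on $\tilde J$ follows from the one on $J$, applied to $1/\lambda$.

\subsection{The lower bound}
Expanding $hw_0$ in the basis, we have
\begin{equation}\label{weq}
r(x):=(h-\beta_0(x))w(x)=\sum_{j\ne0}\beta_j(x)w(x-jL)\pq a .
\end{equation}
Here $\beta_0=\omega+O(L^{-2})$ is constant on $\Z+s$. Let $x_0$ be the first point of $\Z+s$ beyond $2\omega^{-1/2}$, and let $x_1$ be the last one before $0.9L$. On $[x_0,x_1]$ we have $V-\beta_0\ge\omega$, so $h-\beta_0$ satisfies the maximum principle there.

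Since $w=g+O(1/L)$, we have $w\ge cL^{-1/4}$ for $|x|\le x_0$. For a small $\eps>0$, put $f(x)=w(x_0)e^{-\Phi(x)-\eps(x-x_0)}$. With $\kappa=\kappa(bx)$,
$$(h-\beta_0)f=\big(2\cosh\kappa-2\cosh(\kappa+\eps)+O(1/L)\big)f\le0 .$$
Let $\varrho=|w(x_1)|+f(x_1)+\sup|r|/\omega\pq e^{-\Phi(0.9L)}$. Then $w-f+\varrho$ is a supersolution which is non-negative at $x_0$ and $x_1$. Hence $w\ge f-\varrho\ge f/2$ on $[x_0,0.6L]$. As $\eps$ is arbitrary, (1) is proved.

Now let $X_*=(L-1)/2$. On $[X_*,x_1]$ we have $V-\beta_0\ge c$, so $w(X_*)e^{-c'(x-X_*)}+\varrho$ dominates $w$ for a small $c'>0$. Therefore
\begin{equation}\label{ratio}
0<w(X_*+1)\le(1-c)w(X_*),\qquad w(X_*)^2=ae^{o(L)} .
\end{equation}

\subsection{The hopping coefficient}
To see that $\beta_1$ is almost constant, we need a bound in the complex domain. Its proof is in the appendix.

\begin{lemma}\label{complex}
For every sufficiently small $y>0$ and large $L$, the function $w$ is analytic in a neighbourhood of $|\Im z|\le yL$, and
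$$|w(z)|\le e^{-\Phi(\Re z)+Cy^{4/3}L}\quad\text{if }\ 0.3L\le\Re z\le0.7L,\ |\Im z|\le yL,$$
with $C$ independent of $y$.
\end{lemma}

Let $\mathrm{Wr}(X)=w_0(X)w_1(X+1)-w_0(X+1)w_1(X)$, and let $|X-L/2|\le L/10$. On the lattice $\Z+X$, put $h_{mn}=\lan w_m,hw_n\ran$ and $N_{mn}=\sum_{x\le X}w_mw_n$. Summation by parts gives
$$-\mathrm{Wr}(X)=\sum_{x\le X}(w_0\,hw_1-w_1\,hw_0)=\sum_n(N_{0n}h_{n1}-N_{1n}h_{n0}).$$
The terms with $n\ne0,1$ are $\pq a^{|n|+|n-1|}$. The other two add up to
$$(N_{00}-N_{11})h_{01}+N_{01}(h_{11}-h_{00}).$$
Here $N_{00}-N_{11}=1+O(e^{-cL})$, $N_{01}\pq a$ and $h_{11}-h_{00}\pq\tilde a$. So
\begin{equation}\label{wr}
\beta_1(X)=-\mathrm{Wr}(X)+O(ae^{-cL}).
\end{equation}

Let $\chi_L(X)=(\pi L)^{-1/2}e^{-(X-L/2)^2/L}$. Its Fourier transform at a non-zero integer $l$ has modulus $e^{-\pi^2l^2L}$. Using $\beta_1\pq a$ and \eqref{wr}, we get, uniformly in $k$,
$$\hat\beta_1(k)=-\int_{|X-L/2|\le L/10}\mathrm{Wr}(X)e^{-2\pi{\rm i}kX}\chi_L(X)\,dX+O(ae^{-cL}).$$
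For $k\ne0$, move the segment to $\Im X=-yL\,{\rm sgn}\,k$. Since $w$ is even and $\Phi(x)+\Phi(L-x)=\Phi(L)$ on $[0,L]$, Lemma \ref{complex} gives $|\mathrm{Wr}|\le Cae^{Cy^{4/3}L}$ on the new contour. The factor $\chi_L$ is at most $e^{y^2L}$. We gain $e^{-2\pi yL}$ on the horizontal side and $e^{-L/100}$ on the vertical sides. Fixing $y$ small, we obtain $|\hat\beta_1(k)|\le ae^{-cL}$ for all $k\neq0$. Together with $\hat\beta_1(k)\pq\tilde a^{|k|}$ for large $|k|$, this proves the last estimate in (3).

Finally, this estimate and \eqref{wr} give
$$J=\mathrm{Wr}(X_*)+O(ae^{-cL})=w(X_*)^2-w(X_*+1)^2+O(ae^{-cL}),$$
which is $ae^{o(L)}$ by \eqref{ratio}. Proposition \ref{wannier} is proved.\qed

\section{An effective operator for the pair}

From now on $1\le\lambda\le\frac65$, so that $a\le\tilde a=\sigma\tau$.

\begin{prop}\label{pair}
Given $\eps_0>0$, for large $L$ there is a non-empty open interval $I$, on which $U=\sigma e^{o(L)}$, with the following property. For $U\in I$ there are $E_0\in\R$, $T>0$, a real symmetric quasi-periodic matrix $B$ on $\Z$ with $\|B\|_*\le\eps_0$, and isometries $\cW:\ell^2(\Z)\to\ell^2((\Z+s)^2)$, such that for every $s$
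$$H\cW=\cW\big(E_0+T(\Delta+B(s))\big).$$
Moreover,
\begin{equation}\label{loc}
|\cW\delta_m(x)-w_m(x_1)w_m(x_2)|\le e^{-cL}e^{-2|x/L-(m,m)|}.
\end{equation}
\end{prop}

\subsection{The harmonics of the interaction energy}
The interaction energy of two particles in the state $w_0$ is $U\sum_{x\in\Z+s}w(x)^4$. The Fourier coefficients of this sum are
$$\tau_k:=\int w^4e^{-2\pi{\rm i}kx}dx=\alpha\int_{u_1+\dots+u_4=kL}\prod_i\tilde w(u_i)\,du_1du_2du_3 .$$
We claim that
\begin{equation}\label{tauk}
cL^{-1/2}\le\tau_0\le1,\qquad \tau_1=\tau e^{o(L)}>0,\qquad \tau_k\pq\tau\tilde a^{|k|-1}\quad(k\ne0).
\end{equation}
The first assertion follows from $w=g+O(1/L)$, and the third from Lemma \ref{rates}(2).

For the second, consider the set where all $|u_i-L/4|\le L/8$. Outside it, $\sum\tilde\Phi(u_i)\ge4\tilde\Phi(L/4)+cL$, by Lemma \ref{rates}(2), scaling and compactness. So the outside contributes $O(\tau e^{-cL})$. Inside it, the integrand is positive by Proposition \ref{wannier}(1), and is at least $\tau e^{-o(L)}$ when all $|u_i-L/4|\le1$. This proves \eqref{tauk}.

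We put $U_0=2\tilde J/\tau_1=\sigma e^{o(L)}$, and assume from now on that
$$U_0/2\le U\le2U_0 .$$

\subsection{Removing the excited levels}
Let $P=\Pi\otimes\Pi$. This is the spectral projection of $H_0$ inside the circle $|z-2\omega|=\omega$. Let $P'$ be the corresponding projection of $H$.

Take either of the two-particle weights in \eqref{weights}, using $\cF_2$ for the second one. On the circle, $(H_0-z)^{-1}$ is $O(L)$ in the weighted norm, by Lemma \ref{agmon}. The operator $H_0$ is bounded in this norm, and $D$ commutes with the weight. So the Neumann series gives $P=O(1)$ and $P'-P=O(UL)$. Since $PH(1-P)=UPD(1-P)$, Lemma \ref{nagy} gives an isometry $\cV_1$ with
\begin{equation}\label{V1}
\cV_1=P+O(UL),\qquad \cV_1^*H\cV_1=PHP+R,\qquad R=O(U^2L^2),
\end{equation}
in each of the weighted norms.

We use the basis $w_n=w_{n_1}\otimes w_{n_2}$, $n\in\Z^2$, of $\Ran P$. In this basis $H_0$, $D$ and $R$ are real symmetric quasi-periodic matrices, and $R$ is continuous in $U$.

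\begin{lemma}\label{entries}
We have $\hat D_{mn}(k)\pq\min(a^{|m-n|},\tau^{|k|})$ and $\hat R_{mn}(k)\pq\sigma^2\min(a^{|m-n|},\tau^{|k|})$.
\end{lemma}
\proof
We treat $R$; the proof for $D$ is the same. On each fiber,
$$|R_{mn}(s)|\le\|e^{-\varphi_n}w_m\|\,\|R\|_{\varphi_n}\|e^{\varphi_n}w_n\| .$$
By \eqref{triangle}, and since $\eta$ is arbitrary, this is $\pq\sigma^2a^{|m-n|}$.

Next, $\hat R_{mn}(k)=\lan e^{2\pi{\rm i}kx_1}w_m,Rw_n\ran_{L^2(\Omega)}$. By \eqref{poisson},
$$|\cF_2w_n|\le\Lambda,\qquad|\cF_2(e^{2\pi{\rm i}kx_1}w_m)|(u)\le\Lambda(u_1-kL,u_2),$$
where $\Lambda(u)=\sum_j|\tilde w(u_1+jL)\tilde w(u_2-jL)|$. Lemma \ref{rates}(3) and $\tilde w\pq e^{-\tilde\Phi}$ give $\|e^{(1-\eta)\Psi(u_1+u_2)}\Lambda\|_{L^2(\tilde\Omega)}\pq1$. Now insert the weight $\psi(u_1+u_2)$ and use $\Psi(u)+\Psi(u-kL)\ge|k|\Psi(L)$. We get $\hat R_{mn}(k)\pq\sigma^2\tau^{|k|}$.\qed

\smallskip
Bounds of this form pass to $\|\cdot\|_*$, because $\min(X,Y)\le X^{1-\eps}Y^\eps$. For example, the part of $D$ with $|m-n|\ge j$ has norm $\pq a^j$, and the part with $k\ne0$ has norm $\pq\tau$.

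\subsection{Removing the unpaired states}
Let $K$ be the matrix of $\cV_1^*H\cV_1-2\hat\beta_0(0)$. Then $K=K^0+UD+R$, where $K^0$ comes from $H_0$ and is described by Proposition \ref{wannier}. Let $Q$ be the projection on the indices with $n_1=n_2$, whose range we identify with $\ell^2(\Z)$. Put
$$\gamma=U\tau_0=\sigma e^{o(L)},\qquad T=2J^2/\gamma=(a^2/\sigma)e^{o(L)} .$$
All errors in this subsection are measured in $\|\cdot\|_*$. We make three observations.

(i) \emph{We have $K=\gamma Q+o(\gamma)$.} Indeed, $K^0\pq\tilde a=\sigma\tau$ and $R\pq\sigma^2$. The off-diagonal part of $D$ is $\pq a$. The entry $D_{nn}$ has mean $\tau_0$ if $n_1=n_2$, and is $\pq a^2$ otherwise. Hence $UD-\gamma Q\pq\sigma\tau$.

(ii) \emph{Let $Y=QK(1-Q)+(1-Q)KQ$, and let $Y_0$ be the same blocks of the adjacency matrix of $\Z^2$. Then $Y=-JY_0+o(J)$.} Indeed, the nearest neighbour part of $K^0$ is given by Proposition \ref{wannier}(3). The rest of the contribution of $K^0$ is $\pq a^2$, and that of $UD+R$ is $\pq\sigma a$.

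(iii) \emph{With $d(s):=K_{00}(s)$, we have $QKQ={\rm diag}(d(s-mL))_{m\in\Z}+o(T)$.} Indeed, distinct paired indices are at distance at least $2$, so the off-diagonal part is $\pq a^2$.

Write $K/\gamma=Q+A+Y/\gamma$. Then $A$ commutes with $Q$, and $A=o(1)$ by (i). Let $Q'$ be the spectral projection of $K/\gamma$ inside $|z-1|=\frac12$. The corresponding projection of $Q+A$ is $Q$. Expanding the resolvent around $Q+A$, we get
$$Q'-Q=Y/\gamma+o(J/\gamma).$$
Apply Lemma \ref{nagy} to $K-\gamma$, whose block $Q(K-\gamma)Q$ is $o(\gamma)$. We obtain an isometry $\cV_2=Q+O(J/\gamma)$ with
$$\cV_2^*K\cV_2=QKQ+\gamma^{-1}QY^2Q+o(T).$$
Counting paths of length two gives $QY_0^2Q=4+2\Delta$. So by (ii) and (iii),
\begin{equation}\label{eff}
\cV_2^*K\cV_2={\rm diag}(d(s-mL))+T(2+\Delta)+o(T),
\end{equation}
uniformly for $U\in[U_0/2,2U_0]$.

\subsection{Choice of the interaction}
The function $d$ is real. It is also even, since $x\mapsto-x$ preserves $H$ and $w$. For $k\ne0$,
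$$\hat d(k)=2\hat\beta_0(k)+U\tau_k+\hat R_{00}(k).$$
For $|k|\ge2$, the three terms are $\pq\tilde a^{|k|}$, $\pq\sigma\tau\tilde a^{|k|-1}=\tilde a^{|k|}$ and $\pq\sigma^2\tau^{|k|}=\tilde a^2\tau^{|k|-2}$. Hence
$$\sum_{|k|\ge2}|\hat d(k)|e^{2\pi|k|}\pq\tilde a^2 .$$
By Lemma \ref{rates}(1), this sum is $o(T)$.

For $k=1$ we have $\hat R_{00}(1)\pq\sigma^2\tau=\sigma\tilde a$, so
$$\hat d(1)=-2\tilde J+U\tau_1+o(\tilde J).$$
This is a real continuous function of $U$. It is negative at $U_0/2$ and positive at $2U_0$, so it has a zero in between. Let $I$ be an open interval around such a zero on which $|\hat d(1)|<T/L$. For $U\in I$, \eqref{eff} becomes
$$\cV_2^*K\cV_2=\hat d(0)+2T+T(\Delta+B),\qquad\|B\|_*=o(1).$$

Define $\cW\delta_m=\sum_n(\cV_2)_{n,(m,m)}\cV_1w_n$. This is an isometry onto a spectral subspace of $H$, and it has the required intertwining property with $E_0=2\hat\beta_0(0)+\hat d(0)+2T$.

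It remains to check \eqref{loc}. Fix a small $\eta$. Then $\varphi(x)\ge2|x|/L-C$, so \eqref{V1} gives
$$e^{2|x/L-n|}(\cV_1w_n-w_n)(x)\pq\sigma,\qquad e^{2|x/L-n|}w_n(x)\pq1 .$$
Since $\|\cV_2-Q\|_*\pq a/\sigma\le\tau$, we get \eqref{loc}. Proposition \ref{pair} is proved.\qed

\section{Ballistic motion}

\begin{prop}\label{motion}
There is an absolute constant $\eps_0>0$ with the following property. Let $L$ be irrational, let $B$ be a real symmetric quasi-periodic matrix on $\Z$ with $\|B\|_*\le\eps_0$, and let $F=\Delta+B(s)$ for some $s$. Assume that $\sum_ne^{|n|}|f_n-\delta_{n0}|\le\eps_0$. Then the spectral measure $\mu_f$ of $f$ for $F$ has a non-zero a.c.\ part. Moreover, there are a vector $f_{\rm ac}$ with $\lan f_{\rm ac},f\ran\ne0$ and a constant $C$ such that
$$\limsup_{t\to\infty}\big\|1_{\{|n|\le vt\}}e^{-{\rm i}tF}f_{\rm ac}\big\|\le Cv,\qquad0<v\le\tfrac14 .$$
\end{prop}

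\subsection{Reduction to a cocycle}
Write $\Delta=S+S^{-1}$, where $S_{n,n+1}=1$. Let $[X]_{\ge2}$ be the part of a matrix with $n-m\ge2$. For $|z|<2$, we look for a strictly upper triangular quasi-periodic matrix $X(z)$ with $[(F-z)(1+X)]_{\ge2}=0$, that is,
$$X=-S^{-1}\big[(S^{-1}-z+B)X+B\big]_{\ge2}.$$
The linear part of the right-hand side has norm at most $e^{-2}(e^{-2}+2+\eps_0)<\frac12$ for $\|\cdot\|_*$. So there is a unique solution. It is $O(\eps_0)$, analytic in $z$, and real for real $z$.

The matrix
$$M(z):=(1+X)^{\mathsf T}(F-z)(1+X)$$
is symmetric. It has no entries with $n-m\ge2$, because the first factor is lower triangular. Hence it is tridiagonal, with entries $M_{n,n+1}=p_n=1+O(\eps_0)$ and $M_{nn}=q_n=-z+O(\eps_0)$. The equation $M(z)\phi=0$ reads
$$\binom{\phi_{n+1}}{p_n\phi_n}=A(z,s-nL)\binom{\phi_n}{p_{n-1}\phi_{n-1}},\qquad A=\begin{pmatrix}-q_0/p_0&-1/p_0\\p_0&0\end{pmatrix}.$$
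We have $\det A=1$, and $A$ is $O(\eps_0)$-close to $\left(\begin{smallmatrix}z&-1\\1&0\end{smallmatrix}\right)$ on $|\Im s|<1$.

For $|z|\le\frac32$ we have $\|A^{\pm1}\|<e$, so all solutions are $O(e^{|n|})$. The matrices $F$ and $(1+X)^{\pm1}$, and their transposes, act on such sequences. Thus $\phi\mapsto(1+X)\phi$ is a bijection onto the solutions of $Fu=zu$ which are $O(e^{|n|})$. Let $u^1(z)$ and $u^2(z)$ correspond to $(\phi_0,p_{-1}\phi_{-1})=(1,0)$ and $(0,1)$. They are analytic in $z$. We have $u^1_0=1+O(\eps_0)$ and $|u^1_n|\le2e^{|n|}$, so
\begin{equation}\label{overlap}
\Big|\sum_n\bar f_nu^1_n(z)\Big|\ge\frac12 .
\end{equation}

For $E\in[-1,1]$, a uniformly bounded constant conjugacy brings $A(E,\cdot)$ within $O(\eps_0)$ of the rotation by $\arccos(E/2)$. So the rotation number $\rho(E)$ of $(-L,A(E,\cdot))$, which is continuous in $E$, covers an interval of length $\frac17$. Fix $\gamma_0$ so small that $\mathcal Q=\mathcal Q(-L,\gamma_0)$ meets every such interval in positive measure. Then take $\eps_0$ small enough for Theorem \ref{afk}.

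For $E\in\Sigma_0:=[-1,1]\cap\rho^{-1}(\mathcal Q)$, the cocycle is conjugate to rotations by a uniformly bounded conjugacy. The same conjugacy brings $A(E',\cdot)$ within $C|E-E'|$ of these rotations, so $|\rho(E')-\rho(E)|\le C|E-E'|$. As $\rho(\Sigma_0)$ has positive measure, so does the closure $\Sigma$ of $\Sigma_0$ (cf.\ the proof of \cite[Theorem 1.1]{AFK}). On $\Sigma$, all iterates of the cocycle are uniformly bounded.

\subsection{Absolute continuity}
Let $E\in\Sigma$, let $N$ be large and let $|z-E|\le2/N$. By Gronwall's inequality, the iterates of $A(z,\cdot)$ are bounded up to time $3N$. Hence, for $j=1,2$,
$$|u^j_n(z)|\le Ce^{\max(|n|-3N,0)} .$$
Let $\zeta$ be a Lipschitz function equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $y_n=\zeta(n/N)u^j_n(z)$. Then $\|y\|\le CN^{1/2}$, and
$$((F-z)y)_m=\sum_lF_{m,m+l}\Big(\zeta\big(\tfrac{m+l}N\big)-\zeta\big(\tfrac mN\big)\Big)u^j_{m+l}(z).$$
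For each $l$, at most $10N$ values of $m$ contribute, and for them $|u^j_{m+l}|\le Ce^{|l|}$. Since $\|F\|_*$ is bounded, $\|(F-z)y\|\le CN^{-1/2}$. Consequently, for every $\xi\in\ell^2(\Z)$,
\begin{equation}\label{quasi}
|\lan\xi,y\ran|\le CN^{-1/2}\,\|(F-E-{\rm i}/N)^{-1}\xi\| .
\end{equation}

Take $\xi=f$, $j=1$ and $z=E$. By \eqref{overlap},
$$\liminf_{N\to\infty}\Im\lan f,(F-E-{\rm i}/N)^{-1}f\ran>0,\qquad E\in\Sigma .$$
So the density $\mu_f'$ is positive a.e.\ on $\Sigma$. This is the first assertion of Proposition \ref{motion}.

\subsection{The estimate at every time}
Let $\nu_n(E)$ be the density of the a.c.\ part of the spectral measure of the pair $(\delta_n,f)$. For a.e.\ $E$ we have $F\nu(E)=E\nu(E)$ and $|\nu_n|^2\le\mu'_{\delta_n}\mu_f'$. Also $\sum_n(1+n^2)^{-1}\mu'_{\delta_n}<\infty$ a.e. So we can choose $\Sigma'\subset\Sigma$ of positive measure, carrying no singular part of $\mu_f$, on which $|\nu_n|\le C(1+|n|)$ and $\nu$ solves this equation. Then
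$$1_{\Sigma'}\nu=\vartheta_1u^1+\vartheta_2u^2,$$
where the $\vartheta_j$ are bounded functions supported in $\Sigma$. Put $f_{\rm ac}=1_{\Sigma'}(F)f$, so that $\lan f_{\rm ac},f\ran=\mu_f(\Sigma')>0$.

Let $N=\lceil vt\rceil$, and let $\xi$ be a unit vector supported in $[-N,N]$. With $\xi^j(z):=\sum_n\bar\xi_nu^j_n(z)$, we have
$$\lan\xi,e^{-{\rm i}tF}f_{\rm ac}\ran=\sum_{j=1,2}\int e^{-{\rm i}tE}\xi^j(E)\vartheta_j(E)\,dE .$$
By the spectral theorem, $\int_\R\|(F-E-{\rm i}/N)^{-1}\xi\|^2dE=\pi N$. So \eqref{quasi} and Cauchy's estimate give
\begin{equation}\label{sup}
\int_\Sigma\ \sup_{|z-E|\le1/N}\big(|\xi^j(z)|^2+N^{-2}|\partial_z\xi^j(z)|^2\big)\,dE\le C .
\end{equation}

Let $\ell=\pi/t$, which is at most $1/N$ for large $t$. The substitution $E\to E+\ell$ changes the sign of $e^{-{\rm i}tE}$. Hence twice the $j$-th integral is bounded by
$$\int|\xi^j(E)|\,|\vartheta_j(E)-\vartheta_j(E+\ell)|\,dE+\int|\xi^j(E)-\xi^j(E+\ell)|\,|\vartheta_j(E+\ell)|\,dE .$$
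Both integrands are supported in $\Sigma\cup(\Sigma-\ell)$. By \eqref{sup}, the sum is at most
$$C\|\vartheta_j-\vartheta_j(\cdot+\ell)\|_{L^2}+CN\ell .$$
This bound does not depend on $\xi$, and it tends to $C\pi v$ as $t\to\infty$. Proposition \ref{motion} is proved.\qed

\subsection{Proof of Theorem \ref{main}}
Take $\eps_0$ from Proposition \ref{motion} and $I$ from Proposition \ref{pair}. By Lemma \ref{rates}(1), $I$ is located as stated. After changing $\theta$ by an integer, the site $n_0$ becomes a point $x_0\in\Z+s$ with $|x_0|\le\frac12$, where $s=\theta L$.

Let $u(0)=\delta_{(x_0,x_0)}$ and $f=\cW^*u(0)$. By \eqref{loc} and Proposition \ref{wannier}(1),
$$|f_0|\ge cL^{-1/2},\qquad\sum_{m\ne0}e^{|m|}|f_m|\le e^{-cL}.$$
So Proposition \ref{motion} applies to $f/f_0$. The spectral measure of $u(0)$ for $H$ dominates that of $\cW f$, which is an affine image of $\mu_f$. This proves 1).

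For 2), let $f^t=e^{-{\rm i}tTF}f_{\rm ac}$ and $N=vTt$. Let $\Lambda_t$ be the set where $\min(|x_1|,|x_2|)\le NL/2$. By \eqref{loc} and $w\pq e^{-\Phi}$, we have $\sum_{|m|>N}\|1_{\Lambda_t}\cW\delta_m\|\to0$. Therefore
$$\limsup_{t\to\infty}\|1_{\Lambda_t}\cW f^t\|\le\limsup_{t\to\infty}\|1_{\{|m|\le N\}}f^t\|\le Cv .$$
Since the evolution is unitary,
$$|\lan f_{\rm ac},f\ran|=|\lan\cW f^t,u(t)\ran|\le\|1_{\Lambda_t}\cW f^t\|+\|f_{\rm ac}\|\,\|1_{\Lambda_t^c}u(t)\| .$$
For small $v$, this gives $\liminf_{t\to\infty}\|1_{\Lambda_t^c}u(t)\|>0$. This is 2), with speed $vTL/4$.\qed

\appendix
\section{Proof of Lemmas \ref{rates}, \ref{agmon} and \ref{complex}}

\noindent{\bf Proof of Lemma \ref{rates}.}
(1) We have $\kappa(y)=\frac1{2\pi}\int_0^{2\pi}\log(2\cosh\kappa(y)-2\cos x)\,dx$. So $\Phi(L)/L$ is the mean of
$$\log\big(2-2\cos x+\lambda(2-2\cos y)\big)$$
over both variables. Exchanging $x$ and $y$ gives $\Phi(L)-\tilde\Phi(L)=L\log\lambda$. Next,
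$$b\big(\tilde\Phi(L)-4\tilde\Phi(L/4)\big)=2\int_0^{\pi/2}\big(\tilde\kappa(\pi-y)-\tilde\kappa(y)\big)dy=\Gamma .$$
Thus $\tilde a^2\sigma/a^2=e^{(4\pi\log\lambda-\Gamma)/b}$.

The integrand in \eqref{Gamma} is the integral of $(1+x^2)^{-1/2}$ between $\lambda^{-1/2}\sin y$ and $\lambda^{-1/2}\cos y$. The mean of $x^2$ on this interval is $(1+\sin y\cos y)/(3\lambda)\le1/(2\lambda)$. By Jensen's inequality, for $\lambda\le\frac65$,
$$\Gamma\ge\frac{8(\sqrt2-1)}{\sqrt{\lambda+1/2}}>2.5>4\pi\log\frac65 .$$

(2) As $\tilde\Phi(u)$ is strictly increasing in $|u|$, we may assume that $u_i\ge0$ and $k>0$. The function $p(u)=\tilde\Phi(u)-u\tilde\Phi(L)/L$, $u\ge0$, extends to an odd $L$-periodic $C^1$ function. It vanishes at $0$ and $L/2$, and is strictly convex in between, so it is negative there. We must show that $\sum p(u_i)\ge4p(L/4)$ on the torus $\sum u_i\equiv0\pmod L$.

At a minimum, all the $p'(u_i)$ are equal, so $u_i\equiv\pm u$ for some $u$. If two signs of each kind occur, the sum vanishes. If exactly three signs agree, then $2u\equiv0$, and the sum vanishes again. If all agree, then $4u\equiv0$, and the sum is negative only when all $u_i\equiv L/4$. This proves (2), including the case of equality.

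(3) We may assume $u_i\ge0$. Since $\Psi(L)\le\tilde\Phi(L)$, we may also reduce modulo $L$ and assume $u_i\le L$. On $[L/2,L]$, the derivative of $u_1\mapsto\tilde\Phi(u_1)-\Psi(u_1+u_2)$ has the sign of
$$L-u_1-\tfrac12\dist(u_1+u_2,L\Z),$$
which is decreasing in $u_1$. So the minimum over this interval is attained at an endpoint, and the endpoint $L$ reduces to $0$. Arguing in the same way for $u_2$, we may assume $u_i\le L/2$. There $\tilde\Phi$ is convex, and with $u=u_1+u_2$,
$$\tilde\Phi(u_1)+\tilde\Phi(u_2)\ge2\tilde\Phi(u/2)=\int_0^u\tilde\kappa(by/2)\,dy\ge\Psi(u).\qed$$

\medskip
\noindent{\bf Proof of Lemma \ref{agmon}.}
Let $e^\varphi(A-z)e^{-\varphi}v=f$. Let $\|v\|_{\rm out}$ be the norm of $v$ outside the cubes of radius $\delta L/3$ around the wells. Using $2|v(x)v(x+e_i)|\le|v(x)|^2+|v(x+e_i)|^2$ and admissibility, we get
$$\Re\lan v,f\ran\ge\delta\lan v,\mathsf Vv\ran-|z|\|v\|^2 .$$
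Since $\mathsf V\ge c$ outside those cubes,
$$\|v\|_{\rm out}^2\le C\|v\|\|f\|+C\|v\|^2/L .$$

Let $\chi$ be a cut-off with Lipschitz constant $C/L$, equal to $1$ on the cubes of radius $\delta L/2$ and supported in those of radius $3\delta L/4$. The weight is locally constant near the support of $\chi$, so
$$(A-z)\chi v=\chi f+[A,\chi]v,\qquad\|[A,\chi]v\|\le C\|v\|_{\rm out}/L .$$
It follows that
$$\|v\|\le CL\|f\|+C\|v\|_{\rm out}\le CL\|f\|+C(\|v\|\|f\|)^{1/2}+CL^{-1/2}\|v\| ,$$
and hence $\|v\|\le CL\|f\|$.\qed

\medskip
\noindent{\bf Proof of Lemma \ref{complex}.}
We have $w(z)=\alpha^{1/2}\int e^{{\rm i}bzu}\tilde w(u)\,du$, with $\tilde w\pq e^{-\tilde\Phi}$ and $\tilde\Phi(u)\ge c\min(u^2/L,|u|)$. So there is $y_1>0$ such that $w$ is analytic for $|\Im z|\le y_1L$, with
\begin{equation}\label{crude}
|w(z)|\le e^{C(\Im z)^2/L+o(L)} .
\end{equation}
By Proposition \ref{wannier}(2), after decreasing $y_1$, the function $\beta_0$ is also analytic and $O(1/L)$ in this strip. Hence $r=(h-\beta_0)w$ is analytic and at most $e^{CL}$ there.

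Fix a line $\Im z=y'L$ with $|y'|\le y$. By \eqref{weq} and the three lines theorem, $|r|\le ae^{CyL}$ on this line. Next, apply the two constants theorem to $w$ in half-discs of radius $\min(y_1,0.04)L$ centred within distance $1$ of $0.9L$. It gives $|w(z)|\le e^{-\Phi(0.85L)+CyL}$ at the points of the line above or below these centres. For small $y$, both bounds are at most $e^{-\Phi(0.8L)}$.

Let $f(x)=|w(x+{\rm i}y'L)|$. Since $\Re V(x+{\rm i}y'L)\ge V(x)-Cy^2$, we have for large $L$
$$(2+V(x)-Cy^2)f(x)-f(x+1)-f(x-1)\le e^{-\Phi(0.8L)} .$$
Put $\delta=y^{2/3}$. On $[\delta L,0.9L]$ we have $\kappa(bx)\ge c\delta$ and $V-Cy^2\ge c\delta^2$, so the maximum principle applies.

Let $\eta=C_1y^{4/3}$, with $C_1$ large and then $y$ small. Since $2\cosh\kappa-2\cosh(\kappa-\eta)\ge c\delta\eta\ge2Cy^2$, the function $e^{-\Phi(x)+\eta x}$ is a supersolution on this interval. At the left end we use \eqref{crude}, together with $\Phi(\delta L+1)\le Cy^{4/3}L$. We conclude that
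$$f(x)\le e^{Cy^{4/3}L}e^{-\Phi(x)+\eta x}+C\delta^{-2}e^{-\Phi(0.8L)} .$$
For $0.3L\le x\le0.7L$, this is the assertion.\qed

\end{document}
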